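\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}

\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Hb}{\overline{\mathcal{H}}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\Sp}{\mathfrak{S}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Zp}{\mathbb{Z}/p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\gl}{\mathrm{gl}}
\DeclareMathOperator{\Fix}{Fix}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{\Large Artin--Schreier Loci and Cyclic Covers of Prime Degree\\ Are Tautological}
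\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in odd characteristic $p$ every algebraic cycle supported on the closure of the Artin--Schreier locus is tautological in the Chow ring of the moduli space of stable curves. We deduce that over $\mathbb{C}$ the cycle of $\Zp$-covers of the projective line, with marked ramification points, is tautological in cohomology for every prime $p$, every genus and every monodromy. For $p=3$ we prove this in the Chow ring over $\mathbb{C}$. The proof alternates two inductions, one by virtual localization on an orbifold with symmetric isotropy and one by reduction modulo $p$.
\end{abstract}

\section{Introduction}

Let $\Mb_{g,N}$ be the moduli space of stable pointed curves and let $R^*(\Mb_{g,N})\subset A^*(\Mb_{g,N})$ be its tautological ring. A basic problem is to decide which geometrically defined loci have tautological classes. Branched covers give the main examples on both sides. C. Faber and R. Pandharipande \cite{FP} proved that the locus of \emph{all} covers of $\PP^1$ with given ramification profiles is tautological. On the other hand, loci of double covers of curves of positive genus can be non-tautological \cite{GP2}, \cite{vZ}.\\

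J. Schmitt and J. van Zelm \cite{SvZ} developed the intersection theory of the cycles of Galois covers, and gave methods for computing such a cycle when it is known to be tautological. C. Lian \cite{Lian} enlarged the tautological ring by all these cycles and proposed to compare the size of the two rings. Even when the target is rational, a Galois cover cycle need not be tautological. Indeed, a bielliptic curve of genus two is a $(\mathbb{Z}/2)^2$-cover of $\PP^1$, so the non-tautological class on $\Mb_{2,20}$ found in \cite{GP2} comes from such a cycle.\\

The first case to decide is that of the curves
\[
y^p=\prod_{i=1}^n (x-x_i)^{a_i}
\]
with $p$ prime. For $p=2$ these are the hyperelliptic curves, and \cite{FP} applies. For odd $p$ it does not, since the cycle considered there adds up all choices of the exponents $a_i$ and, when $p\geq 5$, covers with larger monodromy groups as well. To our knowledge the earlier general results concern cycles of small dimension. For $n=3$ the cycle is a point, and it is tautological by R. Pandharipande and J. Schmitt \cite[Theorem 6.1]{PS}. For $n\leq 10$ it is tautological in cohomology, because S. Canning, H. Larson and S. Payne \cite{CLP} showed that the even homology of $\Mb_{g,N}$ is tautological up to degree $14$. In characteristic $p$ the same question arises for the Artin--Schreier curves $y^p-y=f(x)$, whose moduli and $p$-rank strata were described by R. Pries and H. J. Zhu \cite{PZ}.\\

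We answer the question in characteristic $p$ in a strong form: for every odd $p$, \emph{every cycle supported on the closure of the Artin--Schreier locus is tautological in the Chow ring} (Theorem \ref{main}). It follows that \emph{over $\mathbb{C}$ the cyclic cover cycles are tautological in cohomology for all primes $p$, all $n$ and all exponents} (Theorem \ref{complex}). For $p=3$ we obtain this in the Chow ring over $\mathbb{C}$ as well.\\

As in \cite{FP}, we draw a relation from virtual localization. The target is an orbifold with two fixed points, whose isotropy groups are $\Sp$ and $\Zp$, so the relation compares cyclic covers with arbitrary covers of degree $p$. For Hodge integrals in degree three, a comparison of this kind was made by J. Bryan, T. Graber and R. Pandharipande \cite{BGP}. Our relation reaches only those monodromies in which many of the $a_i$ are equal. However, after reduction modulo $p$ a cover no longer remembers its exponents, and these special covers turn out to generate the Chow groups of the Artin--Schreier locus. Every other cyclic cover cycle specializes into that locus, and this closes the induction.\\

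Here is the plan of the article. Section 2 recalls what we need about tautological classes and Hurwitz cycles. Section 3 defines the loci and states the theorems. Section 4 proves the localization relation; we refer to this step as \emph{induction from the symmetric group}. Section 5 carries out the \emph{induction by reduction modulo $p$} and proves the theorems, using a description of the Chow groups of the spaces of smooth Artin--Schreier curves. That description is established in section 6, which is independent of sections 4 and 5.

\section{Tautological classes and Hurwitz cycles}

\subsection{Chow groups and specialization}

Throughout, $p$ is an odd prime, $k$ is an algebraically closed field of characteristic $p$, and $K$ is an algebraic closure of the fraction field of the Witt ring $W(k)$. We fix a prime $\ell\neq p$. Chow groups have rational coefficients, and we identify those of a Deligne--Mumford stack with those of its coarse space.

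The ring $R^*(\Mb_{g,N})$ is spanned by the pushforwards of monomials in $\psi$ and $\kappa$ classes from the boundary strata. It contains the Chern classes of the Hodge bundle, and the system of these rings is closed under pushforward by gluing and forgetful maps. A class on a product of moduli spaces is called tautological if it is a sum of exterior products of tautological classes. Since Chow groups inject under extension of the base field, a class defined over $\overline{\mathbb{Q}}$ is tautological over $K$ if and only if it is tautological over $\mathbb{C}$.

We say that $X$ has the \emph{K\"unneth property} if $A_*(X)\otimes A_*(Y)\to A_*(X\times Y)$ is onto for every $Y$. Open subsets of affine spaces have this property. It passes to products, to images under proper surjections, and to spaces stratified by pieces which have it \cite[Section 3]{CL}. By \cite{Keel}, $\Mb_{0,N}$ has the K\"unneth property and its Chow groups are spanned by boundary strata. So every class on a product of spaces $\Mb_{0,N}$ is tautological.

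Taking the special fibre of the closure of a cycle defines the specialization map
\[
\mathrm{sp}:A_*(\Mb_{g,N,K})\longrightarrow A_*(\Mb_{g,N,k}),
\]
see \cite[Section 20.3]{Fu}. It commutes with proper pushforward and exterior products, and it maps the tautological ring onto the tautological ring. Since $\Mb_{g,N}$ is smooth and proper over $\mathbb{Z}$, there is an isomorphism \cite{BE}
\begin{equation}\label{basechange}
H^*(\Mb_{g,N,K},\mathbb{Q}_\ell)\cong H^*(\Mb_{g,N,k},\mathbb{Q}_\ell),
\end{equation}
under which a cycle and its specialization have the same class.

\subsection{The theorem of Faber and Pandharipande}

We work over $K$. Let $\mu=(\mu^1,\dots,\mu^N)$, $N\geq 3$, be partitions of the same integer. Let $\Hb(\mu)$ be the smooth stack \cite{ACV} of admissible covers $C\to T$, where $T$ is a stable $N$-pointed curve of genus zero, the profiles over the markings are $\mu$, and there is no other branching away from the nodes. All points over the markings are labelled. We allow $C$ to be disconnected, and we fix the distribution of the labels among its connected components. The source and the target give maps
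\[
\phi:\Hb(\mu)\to\prod_i\Mb_{g_i,N_i},\qquad \delta:\Hb(\mu)\to\Mb_{0,N},
\]
and $\delta$ is flat, proper and quasi-finite.

\begin{theorem}[{\cite[Proposition 1]{FP}}]\label{FP}
If $C$ is connected, the class $\phi_*[\Hb(\mu)]$ is tautological.
\end{theorem}

The disconnected case is also treated in \cite{FP}. We need the following form of it.

\begin{lemma}\label{hurwitz}
For all $\mu$, all distributions of the labels, and all $\alpha\in A^*(\Mb_{0,N})$, the class $\phi_*\delta^*\alpha$ is tautological.
\end{lemma}
Proof: We use induction on $N$, and we may assume that $\alpha$ is the class of a boundary stratum. If it has positive codimension, then $\delta^*\alpha$ is a linear combination, over the profiles at the nodes, of glued products of spaces $\Hb(\mu')$ with fewer branch points. So the induction hypothesis applies. Together with Theorem \ref{FP} this proves the lemma for connected $C$.

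It remains to treat $\alpha=1$ when $C$ has $c>1$ components. Over $\mathcal{M}_{0,N}$ the space $\Hb(\mu)$ is the fibre product of the spaces of the components. By flatness, $\phi_*[\Hb(\mu)]$ is obtained by pulling back the small diagonal of $(\Mb_{0,N})^c$ to the product of these spaces and pushing forward. The diagonal is a sum of exterior products, so we are back in the connected case.\hfill\qedsymbol

\section{Cyclic covers and Artin--Schreier loci}

\subsection{The cyclic cover cycles}

A \emph{type} of length $n\geq2$ is a tuple $a=(a_1,\dots,a_n)$ of nonzero residues modulo $p$ with sum zero. The curve $y^p=\prod(x-x_i)^{a_i}$ has genus
\begin{equation}\label{genus}
g=\tfrac12(p-1)(n-2).
\end{equation}
For $n+m\geq 3$, let $\Hb_{a,m}$ be the stack of admissible $\Zp$-covers of type $a$ of curves of genus zero, with $m$ further unbranched markings $w_1,\dots,w_m$ on the target and an \emph{arbitrary} ordering of the fibre over each $w_i$. It has a source map $\phi$ to $\Mb_{g,n+pm}$ and a target map $\delta$ to $\Mb_{0,n+m}$. For $\alpha\in A^*(\Mb_{0,n+m})$ we put
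\[
\HH_{a,m}(\alpha)=\phi_*\delta^*\alpha\in A_*(\Mb_{g,n+pm}).
\]
This class does not change when $a$ is multiplied by a unit modulo $p$. Up to a positive factor, $\HH_{a,0}(1)$ is the class of the closure of the locus of covers of type $a$ with marked ramification points, that is, the admissible cover cycle of \cite{SvZ}.

\begin{theorem}\label{complex}
Over $\mathbb{C}$, all the classes $\HH_{a,m}(\alpha)$ are tautological in $H^*(\Mb_{g,n+pm},\mathbb{Q})$. For $p=3$ they are tautological in the Chow ring.
\end{theorem}

The same then holds after forgetting any of the markings. The omitted prime $p=2$ is covered by Lemma \ref{hurwitz}.

\subsection{The Artin--Schreier loci}

\begin{definition}
Let $2g-2+r+pm>0$. A \emph{$\sigma$-curve} of type $(g,r,m)$ is a stable curve $C$ of genus $g$ with $r+pm$ markings, together with an automorphism $\sigma$ satisfying $\sigma^p=1$, such that:
\begin{enumerate}
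\item[(i)] the markings consist of $r$ fixed points $P_1,\dots,P_r$ and $m$ free orbits $O_1,\dots,O_m$, the points within an orbit being unordered;
\item[(ii)] $H^1(C,\mathbb{Q}_\ell)^\sigma=0$.
\end{enumerate}
\end{definition}

Since $p$ is odd, $\sigma$ reverses no edge of the dual graph $\Gamma$ of $C$. Condition (ii) says that $\Gamma/\sigma$ is a tree, and that the quotient of each component by its stabilizer is rational.

The stack of pairs $(C,\sigma)$ satisfying (i) is defined over $W(k)$, and it is finite over $[\Mb_{g,r+pm}/\Sp^m]$. Condition (ii) is preserved under specialization, because $H^1$ of the special fibre of a stable curve injects into $H^1$ of the geometric generic fibre. So the $\sigma$-curves over $k$ have a projective coarse moduli space, which we denote by $Z_{g,r,m}$. We denote the open subset of smooth curves by $Z^\circ_{g,r,m}$.

A cycle on $Z_{g,r,m}$ pushes forward to
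\[
A_*(\Mb_{g,r+pm,k}/\Sp^m)=A_*(\Mb_{g,r+pm,k})^{\Sp^m},
\]
and we call it \emph{tautological} if this image is. The stable reduction of a cover in $\Hb_{a,m}$ is a $\sigma$-curve. Therefore
\begin{equation}\label{support}
\mathrm{sp}\,\HH_{a,m}(\alpha)\ \text{is the image of a cycle on}\ Z_{g,n,m}.
\end{equation}
Our main result is

\begin{theorem}\label{main}
Every algebraic cycle on $Z_{g,r,m}$ is tautological.
\end{theorem}

The case $r=m=0$ gives

\begin{corollary}
Let $g\geq 2$. Every closed subvariety of the closure of the Artin--Schreier locus in $\Mb_{g,k}$ has tautological class in the Chow ring. In particular, this holds for the closure of every component of every $p$-rank, Newton or Ekedahl--Oort stratum of that locus.\hfill\qedsymbol
\end{corollary}

\section{Induction from the symmetric group}

In this section we work over $K$. For integers $d_1,\dots,d_s$ between $1$ and $p-1$, where $s\geq1$, put $D=\sum d_j$ and
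\[
a(d)=(-d_1,\dots,-d_s,\underbrace{1,\dots,1}_{D}).
\]
This is a type of length $n=s+D$. We call its first $s$ branch points the \emph{poles} and the others the \emph{zeros}. A type is \emph{special} if it has this form after reordering and multiplication by a unit.

Fix $(n,m)$. Consider exterior products whose factors are tautological classes or classes $\HH_{a',m'}(\alpha')$, where $a'$ has length $n'$ and $(n',m')<(n,m)$ in the lexicographic order. We say that a class is \emph{lower} if it is a linear combination of images of such products under gluing and forgetful maps.

\begin{proposition}\label{special}
If $a$ is special of length $n$, then $\HH_{a,m}(\alpha)$ is lower for every $\alpha$.
\end{proposition}

Let $a=a(d)$. For $0\leq\nu\leq D$, let $\HH^\nu(\alpha)$ be the image of $\HH_{a,m}(\alpha)$ under the map that forgets the points over all the zeros except the first $\nu$. We shall prove by induction on $\nu$ that $\HH^\nu(\alpha)$ is lower for every $\alpha$. The case $\nu=D$ is the proposition. We may assume that $\alpha$ is the class of the stratum given by a stable tree $\tau$.

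\subsection{The target orbifold}

Let $\epsilon_j$ be the elementary symmetric polynomials in $y_1,\dots,y_p$, and put
\[
Y=\big\{([y_1:\dots:y_p:z],c)\in\PP^p\times\A^{p-1}\ :\ \epsilon_j(y)=c_jz^j\ \text{for}\ 1\leq j\leq p-1\big\}.
\]
The chart $z=1$ is $\A^p$. On $z=0$ the $y_i$ are the $p$ distinct $p$-th roots of a nonzero constant. There the differentials of the $\epsilon_j$ are independent, so $Y$ is smooth of dimension $p$. The divisor $z=0$ consists of $(p-1)!$ copies of $\A^{p-1}$. The group $\Sp$ permutes them transitively, and each stabilizer is generated by a $p$-cycle, which acts nontrivially on the normal bundle $\OO(1)$.

Let $\mathcal{X}=[Y/\Sp]$. Its coarse space is $\PP^1\times\A^{p-1}$, with coordinates $q=\epsilon_p(y)/z^p$ and $c$. Let $\Gm$ act with weight $1$ on the $y_i$, weight $0$ on $z$ and weight $j$ on $c_j$. There are two fixed points:
\begin{center}
\begin{tabular}{l|l|l}\hline
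fixed point & isotropy & tangent space\\ \hline
$0$ & $\Sp$ & the permutation representation, with weight $1$\\ \hline
$\infty$ & $\Zp$ & lines of weights $-1,1,2,\dots,p-1$\\ \hline
\end{tabular}
\end{center}
The fibre $c=0$ of $Y$ is the union of $(p-1)!$ lines, which join the origin to the points over $\infty$.

\subsection{The localization relation}

Consider twisted stable maps $\mathcal{T}\to\mathcal{X}$ of genus zero \cite{AGV} on which $q$ has degree $D$, with the following markings:
\begin{itemize}
\item $s$ poles, the $j$-th of which maps to the sector of $\{z=0\}$ where $\OO(1)$ has age $d_j/p$;
\item $b=(p-1)D$ \emph{simple points}, which map to the sector of a transposition;
\item $m$ untwisted points $w_1,\dots,w_m$.
\end{itemize}
Composing with $\mathcal{X}\to B\Sp$ gives a cover $C$ of degree $p$ of the coarse curve of $\mathcal{T}$. Let $\mathcal{M}$ be the stack of those maps for which $C$ is connected, together with an ordering of the fibre of $C$ over each $w_i$. By the Riemann--Hurwitz formula, $C$ has the genus (\ref{genus}). The function $c$ is constant on $\mathcal{T}$, and $c:\mathcal{M}\to\A^{p-1}$ is proper.

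By adjunction $-K_Y=\OO\big(p+1-\frac{p(p-1)}{2}\big)$, and $\OO(1)$ has degree $D/p$ on $\mathcal{T}$. The tangent bundle has age $d_j/p$ at the $j$-th pole and age $1/2$ at a simple point. Hence the virtual dimension of $\mathcal{M}$ is
\begin{align}
&(p-3)+\frac{D}{p}\Big(p+1-\frac{p(p-1)}{2}\Big)+\Big(s-\frac{D}{p}\Big)+\frac{(p-1)D}{2}+m\nonumber\\
&\qquad=(p-1)+(n+m-2).\label{vdim}
\end{align}

Divide the simple points into blocks $B_1,\dots,B_D$ of size $p-1$, and choose $t_i\in B_i$. Let
\[
\rho:\mathcal{M}\to\Mb_{g,s+\nu+pm}
\]
send a map to the stabilization of $C$, marked by the points over the poles, the ramification points over $t_1,\dots,t_\nu$, and the fibres over the $w_i$. In the tree $\tau$ replace the leg of the $i$-th zero by the $p-1$ legs of $B_i$, for every $i$. This gives a stratum of $\Mb_{0,s+b+m}$. Let $\beta$ be the pullback of its class to $\mathcal{M}$.

The map $\rho$ is $\Gm$-invariant and $\rho\times c$ is proper. Writing $u$ for the equivariant parameter, we get a class
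\[
\Xi=(\rho\times c)_*\big(\beta\cap[\mathcal{M}]^{\vir}\big)\in A_*^{\Gm}(\Mb_{g,s+\nu+pm}\times\A^{p-1})\cong A_*(\Mb_{g,s+\nu+pm})[u].
\]
Give $u$ the dimension $-1$. By (\ref{vdim}), the polynomial $\Xi$ is homogeneous of dimension $\dim\alpha+1$. Virtual localization \cite{GP1} gives
\begin{equation}\label{loc}
\Xi=(p-1)!\,u^{p-1}\sum_F\rho_*\Big(\frac{\beta\cap[F]^{\vir}}{e(N_F^{\vir})}\Big),
\end{equation}
where $F$ runs over the fixed loci. \emph{The coefficient of $u^{-1}$ on the right of (\ref{loc}) is therefore zero.} This is a relation among classes of dimension $\dim\alpha$.

\subsection{The fixed loci}

The fixed loci are indexed in the usual way by decorated trees; see \cite{Liu} for the formalism in the orbifold case. Each vertex lies over $0$ or $\infty$. Each edge is a component of $\mathcal{T}$ on which $q=x^h$ in a suitable coordinate $x$, and the degrees $h$ add up to $D$. Over an edge, $C$ is the normalization of $y^p=x^h$. This is one rational curve if $p\nmid h$, and $p$ disjoint rational curves if $p\mid h$. The poles lie over $\infty$ and the simple points lie over $0$.

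\begin{lemma}\label{contribution}
Each coefficient of the contribution of a fixed locus to (\ref{loc}) is a linear combination of classes obtained, by gluing and forgetting, from exterior products of the following factors:
\begin{enumerate}
\item[(i)] a tautological class for each stable vertex over $0$, and for each stable vertex over $\infty$ without twisted points;
\item[(ii)] a class $\HH_{a',m'}(\alpha')$ for each stable vertex over $\infty$ with $n'>0$ twisted and $m'$ untwisted special points, where $a'$ has length $n'$.
\end{enumerate}
\end{lemma}
Proof: The normal bundle in $Y$ of one of the lines of the fibre $c=0$ splits equivariantly into line bundles. These have weight $1$ at $0$ and weights $1,\dots,p-1$ at $\infty$. The weights on the cohomology of the pullback of such a line bundle to an edge lie between its two fibre weights, so they are positive. The tangent bundle of the line contributes one zero weight, which cancels the infinitesimal automorphism of the edge. All tangent weights at $0$ and $\infty$ are nonzero. So the fixed part of the obstruction space vanishes, and $[F]^{\vir}=[F]$.

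Up to finite covers of constant degree, $F$ is the product of the spaces of covers at the stable vertices, with all points over the special points labelled. We keep those distributions of labels for which $C$ is connected. Over $0$ these are the spaces $\Hb(\mu)$ of degree $p$. Over $\infty$ they are the spaces $\Hb_{a',m'}$, or spaces of trivial covers. Note that all orderings of an unramified fibre occur with the same multiplicity. For the $w_i$ this holds by definition. For an edge with $p\mid h$ it holds because one end of the edge lies over $0$, where the $p$ sheets can be attached by any permutation. The map $\rho$ glues the covers of the vertices and forgets markings, since the rational curves over the edges are contracted.

By the normalization sequence, $1/e(N_F^{\vir})$ is a nonzero monomial in $u$ times the following factors. A node on a stable vertex gives $1/(\omega u-\psi)$, where $\omega\in\mathbb{Q}^*$ and $\psi$ comes from the space $\Mb_{0,N}$ of that vertex. A stable vertex $v$ over $0$ gives the inverse equivariant Euler class of $H^0(C_v,\OO)-H^1(C_v,\OO)$ with weight $1$, where $C_v$ is the cover of $v$. This is expressed by the Hodge classes of the components of $C_v$. A stable vertex over $\infty$ gives a class on a stack of $\Zp$-covers whose coarse space is $\Mb_{0,N}$, and such a class is pulled back from $\Mb_{0,N}$. Finally, $\beta|_F$ is a sum of products of classes pulled back from the spaces $\Mb_{0,N}$ of the vertices. Now Lemma \ref{hurwitz} gives (i), and (ii) is the definition of $\HH_{a',m'}$.\hfill\qedsymbol\\

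Proof of Proposition \ref{special}: A vertex over $\infty$ has at most $s+D=n$ twisted special points. If it has exactly $n$, then it carries all the poles, and all the edges have degree one and are incident to it. Its untwisted special points are then among the $w_i$. By Lemma \ref{contribution}, the contribution of $F$ is therefore lower, unless there is such a vertex $v$ which also carries all the $w_i$.

In that case the ages of $\OO(1)$ on $v$ are $d_j/p$ at the poles and $1-1/p$ at the $D$ nodes, so the cover of $v$ has type $a(d)$. Each edge ends at its own vertex over $0$, where its monodromy is a $p$-cycle. A $p$-cycle is not a product of fewer than $p-1$ transpositions. Since $b=(p-1)D$, each of these $D$ vertices carries exactly $p-1$ simple points, and its cover is a rational tail of $C$. Thus the remaining fixed loci are indexed by the partitions of the simple points into $D$ groups of size $p-1$.

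Suppose that two of $t_1,\dots,t_\nu$ lie in one group. Then the contribution is obtained by gluing classes of genus zero to classes $\HH^{\nu'}(\alpha')$ with $\nu'<\nu$. It is lower by the induction hypothesis.

Suppose now that $t_1,\dots,t_\nu$ lie in distinct groups. Then $\rho$ contracts all the tails, and $t_i$ marks the ramification point at which its tail is attached. The class $\beta$ is a product of boundary divisors. Each side of such a divisor contains a pole, a point $w_i$, or at least two blocks, so it is not contained in a group. Hence $\beta|_F=0$, unless each group lies on a single vertex of the tree defining $\beta$. In the latter case $\beta|_F$ is the pullback of $\alpha$ from the space $\Mb_{0,n+m}$ of $v$, if the groups are numbered suitably, with $t_i$ in the $i$-th group for $i\leq\nu$.

By homogeneity, the coefficient of $u^{-1}$ in such a contribution is $\gamma\,\HH^\nu(\alpha)$, where the number $\gamma$ is found by integrating over the moduli of the tails above one point of $\Hb_{a,m}$. The moduli space of a tail has positive degree over $\Mb_{0,p}$, and its Hodge bundle is zero. So $\gamma$ is a nonzero multiple of
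\[
\Big(\int_{\Mb_{0,p}}\psi^{p-3}\Big)^D=1.
\]
The same number $\gamma$ occurs for all these partitions, because they differ by permutations of the simple points. At least one such partition exists, namely $B_1,\dots,B_D$. The vanishing of the coefficient of $u^{-1}$ in (\ref{loc}) thus says that a nonzero multiple of $\HH^\nu(\alpha)$ is lower.\hfill\qedsymbol

\begin{corollary}\label{three}
For $p=3$, all the classes $\HH_{a,m}(\alpha)$ are tautological in the Chow ring over $K$.
\end{corollary}
Proof: Let $a$ have $n_1$ entries equal to $1$ and $n_2$ entries equal to $-1$. Changing the sign of $a$ if necessary, we have $n_1=n_2+3h$ with $h\geq0$. Then $a=a(d)$, where $d$ has $n_2$ entries equal to $1$ and $h$ entries equal to $2$. So every type is special, and we conclude by induction on $(n,m)$.\hfill\qedsymbol

\section{Induction by reduction modulo $p$}

For $p\geq5$ there are types which are not special. We reach them through the spaces $Z_{g,r,m}$.

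\subsection{The locus of smooth curves}

Let $(g,m)\neq(0,0)$, so that $\sigma\neq1$. A point of $Z^\circ=Z^\circ_{g,r,m}$ is a curve $y^p-y=f(x)$ with $\sigma(y)=y+1$, where the poles $x_1,\dots,x_s$ of $f$ have orders $d_j$ prime to $p$. The fixed scheme of $\sigma$ is the divisor
\[
\Fix=\sum_{j=1}^s e_jQ_j,\qquad e_j=d_j+1,
\]
where $Q_j$ lies over $x_j$. We call $e_j$ the \emph{conductor} of $Q_j$. The genus is given by (\ref{genus}) with $n=\sum e_j$; see \cite[Section 2.2]{PZ}. In a family of smooth curves on whose fibres $\sigma\neq1$, the fixed scheme is a relative Cartier divisor, since it is the intersection of the graph of $\sigma$ with the diagonal.

We number the fixed points so that $Q_i=P_i$ for $i\leq r$. A \emph{stratum} of $Z^\circ$ is a locally closed subset obtained by fixing $e_1,\dots,e_r$ and the multiset of the other conductors. It is \emph{large} if all $e_j\leq p$, and \emph{small} otherwise. The \emph{weight} of a large stratum is the pair
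\[
\big(\#\{j\leq s:e_j\neq p\},\ \#\{j\leq r:e_j=p\}\big),
\]
and weights are ordered lexicographically.

A large stratum $S$ determines the special type $a(d)$, with $d_j=e_j-1$. Consider the covers of this type over $K$, marked by the points over the first $r$ poles and by $m$ unramified fibres. Let $\widehat{S}\subset Z_{g,r,m}$ be the set of their stable reductions. It is the special fibre of the closure of an irreducible locus, so it is closed and equidimensional.

\begin{proposition}\label{smooth}
Let $(g,m)\neq(0,0)$.
\begin{enumerate}
\item[(i)] The strata are irreducible and have the K\"unneth property. The large ones have dimension $n+m-3$, and the small ones have smaller dimension.
\item[(ii)] $A_*(Z^\circ)$ is spanned by the closures of the large strata.
\item[(iii)] If $S$ is large, then $\widehat{S}\cap Z^\circ$ is the union of the closure of $S$ and the closures of some large strata of smaller weight.
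\end{enumerate}
\end{proposition}

This is proved in section 6.

\subsection{The boundary}

Write $Z=Z_{g,r,m}$, and let $Z'\subset Z$ be the closed set of curves with a node fixed by $\sigma$. Such a node is separating, since $\Gamma/\sigma$ is a tree. So $Z'$ is the union of the images of the finite maps
\begin{equation}\label{fixedglue}
Z_{g_1,r_1+1,m_1}\times Z_{g_2,r_2+1,m_2}\longrightarrow Z
\end{equation}
which glue two fixed points. Here $Z_{0,r,0}=\Mb_{0,r}$ is allowed as a factor. These maps take products of tautological cycles to tautological cycles.

Now let $(g,m)\neq(0,0)$ and let $C$ have no fixed node. Then $\sigma$ is not the identity on any component, for otherwise that component would meet the rest of $C$ in a fixed node. The components are smooth, because the tree $\tau=\Gamma/\sigma$ has no loops. The vertices of $\tau$ are of two kinds. A \emph{black} vertex $v$ is an invariant component, and gives a point of $Z_v^\circ=Z^\circ_{g_v,r_v,m_v}$ with $(g_v,m_v)\neq(0,0)$. A \emph{white} vertex $w$ is an orbit of $p$ rational components, and gives a point of $\mathcal{M}_{0,n_w}$. There is a black vertex because $C$ is connected.

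Conversely, given curves at the vertices of $\tau$, take $p$ copies of each white one, and for every edge identify the two corresponding orbits equivariantly. The $p$ possible identifications give isomorphic $\sigma$-curves: apply a power of $\sigma$ on one side of the edge. So we obtain a finite map
\[
\gl_\tau:\prod_vZ_v\times\prod_w\Mb_{0,n_w}\longrightarrow Z.
\]
The same construction applies over $K$, and it is compatible with stable reduction. Let $Z_\tau$ be the image of $\prod Z_v^\circ\times\prod\mathcal{M}_{0,n_w}$. The sets $Z_\tau$ stratify $Z\setminus Z'$. The rest of the image of $\gl_\tau$ lies in $Z'$ and in strata whose trees have more edges.

From this description and Proposition \ref{smooth}(i) we see, by induction on $2g-2+r+pm$, that every $Z_{g,r,m}$ has the K\"unneth property.

\subsection{Proof of the theorems}

Proof of Theorem \ref{main}: We use induction on $(g,m,r)$ in the lexicographic order. In genus zero every class is tautological, so let $g>0$.

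Each factor in (\ref{fixedglue}) precedes $Z$ in this order. Indeed, if one factor has genus $g$, then the other has genus zero, and by stability it carries an orbit $O_i$ or at least two of the points $P_i$. By the K\"unneth property and the induction hypothesis, every cycle on $Z'$ is tautological.

Let $Z_{\geq j}$ be the union of $Z'$ and all $Z_\tau$ such that $\tau$ has at least $j$ edges. It is closed, and equals $Z'$ for large $j$. We show by descending induction on $j$ that every cycle on $Z_{\geq j}$ is tautological. Let $\tau$ have $j$ edges. By Proposition \ref{smooth}(i) and (ii), $A_*(Z_\tau)$ is spanned by the restrictions of the cycles
\[
V(S_\bullet)=\Big[\gl_\tau\Big(\prod_v\overline{S_v}\times\prod_w\Mb_{0,n_w}\Big)\Big],
\]
where each $S_v$ is a large stratum of $Z_v^\circ$. By excision it suffices to prove that these are tautological. We do so by induction on the sum of the weights of the $S_v$.

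Attach to each black vertex $v$ the poles and zeros of the special type determined by $S_v$, and regard the orbits $O_i$ as the legs $w_i$. All these poles and zeros together form a special type $a$, of some length $n$, and $\tau$ becomes a stable tree with $n+m$ legs. Let $\alpha$ be the class of its stratum. The exponents add up to zero at each vertex, so the monodromy at every edge is trivial. Hence the covers of type $a$ over this stratum are exactly the curves obtained by the construction $\gl_\tau$ from covers of the given types at the black vertices. In particular they have genus $g$.

By Proposition \ref{special}, $\HH_{a,m}(\alpha)$ is lower. If $(n',m')<(n,m)$, then (\ref{support}) and the first induction hypothesis show that $\mathrm{sp}\,\HH_{a',m'}(\alpha')$ is tautological for every type $a'$ of length $n'$, special or not. Therefore $\mathrm{sp}\,\HH_{a,m}(\alpha)$ is tautological.

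Now forget all the ramification points except $P_1,\dots,P_r$. The resulting class is the image of an effective cycle $W$ on $Z$ with support
\[
\gl_\tau\Big(\prod_v\widehat{S}_v\times\prod_w\Mb_{0,n_w}\Big).
\]
No dimension is lost in forgetting, since this set has dimension $\dim\alpha$ by Proposition \ref{smooth}(i) and (iii). The cycle $W$ is tautological. By Proposition \ref{smooth}(iii), it is the sum of a positive multiple of $V(S_\bullet)$, of multiples of cycles $V(S'_\bullet)$ of smaller total weight, and of a cycle on $Z_{\geq j+1}$. So $V(S_\bullet)$ is tautological.\hfill\qedsymbol\\

Proof of Theorem \ref{complex}: Take $k=\overline{\mathbb{F}}_p$, so that $K$ is isomorphic to $\mathbb{C}$. By (\ref{support}) and Theorem \ref{main}, there is a tautological class $\theta$ over $K$ with $\mathrm{sp}\,\theta=\mathrm{sp}\,\HH_{a,m}(\alpha)$. By (\ref{basechange}), the classes $\theta$ and $\HH_{a,m}(\alpha)$ agree in $\ell$-adic cohomology, and hence in singular cohomology. The statement for $p=3$ is Corollary \ref{three}.\hfill\qedsymbol

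\section{Chow groups of the spaces of smooth Artin--Schreier curves}

In this section we prove Proposition \ref{smooth}, keeping the notation of section 5.1. First we parametrize the strata. Next we show that the small ones have class zero. Finally we lift the large ones to characteristic zero.

\subsection{Parametrization of the strata}

The dimension formula in the next lemma is that of \cite[Theorem 1.1]{PZ}.

\begin{lemma}\label{param}
Every stratum $S$ is the image of an open subset of an affine space under a finite morphism, and
\[
\dim S=n+m-3-\sum_j\lfloor d_j/p\rfloor .
\]
\end{lemma}
Proof: Numbering all the fixed points is a finite cover, so we may assume $r=s$. Choose a coordinate $x$ on $C/\sigma$ with $x_1=\infty$. The cover then has a unique equation in \emph{standard form}: $f=\sum f_j$, where $f_1$ is a polynomial in $x$, each other $f_j$ is a polynomial in $(x-x_j)^{-1}$, and only exponents prime to $p$ occur. Call $x$ \emph{normalized} if $f_1$ is monic and the following holds:
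\begin{itemize}
\item if $s+m\geq2$, the second point in the list $x_1,\dots,x_s,w_1,\dots,w_m$ is $0$, where $w_i$ is the image of $O_i$;
\item if $s+m=1$, the coefficient of $x$ in $f$ is zero.
\end{itemize}
In the second case $g>0$, so $d_1\geq2$. The remaining points and coefficients range over an open subset $U$ of an affine space of the stated dimension. The equations define a family of smooth curves over $U$ \cite[Section 3]{PZ}, and so a morphism $U\to S$.

Start from a coordinate in which $f_1$ is monic. The substitutions preserving this condition are $x\mapsto\eta x+\xi$ with $\eta^{d_1}=1$. In the first case the normalization determines $\xi$. In the second case write $f(x+\xi)=\sum_if^{[i]}(\xi)x^i$. The normalization then says
\[
\sum_{i\geq0}f^{[p^i]}(\xi)^{1/p^i}=0 .
\]
Raising to a large power $p^h$ gives a polynomial equation for $\xi$ with leading term $(d_1\xi^{d_1-1})^{p^h}$. So normalized coordinates exist, they are finite in number, and $\xi$ is integral over the initial data. In particular $U\to S$ is surjective and quasi-finite.

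To prove that it is proper, take a family over a complete discrete valuation ring $R$ with both fibres in $S$. We may replace $R$ by finite extensions. The quotient by $\sigma$ is normal, with an irreducible and generically reduced special fibre of arithmetic genus zero, so it is $\PP^1_R$. The cover is \'etale outside $s$ disjoint sections, whose complement is affine. Hence it has an Artin--Schreier equation with coefficients in $R$, which we put in standard form. The leading coefficients of the $f_j$ are units, because the two fibres have the same conductors. By the previous paragraph, every normalized coordinate on the generic fibre extends over $R$ and gives an $R$-point of $U$. This is the valuative criterion.\hfill\qedsymbol\\

This proves Proposition \ref{smooth}(i). It also shows that $A_*(S)$ is spanned by $[S]$. So the Chow groups of any closed union of strata are spanned by the closures of those strata.

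\subsection{The small strata}

We recall a standard criterion for good reduction; see \cite{SOS}, \cite{GM}. Let $\zeta\in K$ be a primitive $p$-th root of unity and let $\lambda=\zeta-1$. Then $\lambda^{-p}\big((1+\lambda y)^p-1\big)$ is a monic polynomial with integral coefficients which reduces to $y^p-y$, and it is invariant under $\sigma(y)=\zeta y+1$.

\begin{lemma}\label{good}
Let $R$ be $k[[t]]$ or $W(k)[\zeta]$. Let $F$ be a rational function on $\PP^1_R$ which reduces to $f$, and consider the cover
\[
y^p-y=F\qquad\text{or}\qquad(1+\lambda y)^p=1+\lambda^pF,
\]
respectively. Suppose that its geometric generic fibre has the same geometric genus as $C:y^p-y=f$. Then, after a finite extension of $R$, it has a smooth model with special fibre $(C,\sigma)$.
\end{lemma}
Proof: Extend $R$ so that the normalized generic fibre is smooth, and normalize $\PP^1_R$ in the cover. Over the generic point of the special fibre this is the \'etale cover $y^p-y=f$. So the special fibre is irreducible and generically reduced, and it is reduced by normality. Its arithmetic genus equals its geometric genus, so it is smooth.\hfill\qedsymbol

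\begin{lemma}\label{torsion}
Consider a family of smooth $\sigma$-curves of positive genus over a normal variety $B$, with generically distinct sections $Q_i$ such that $\Fix=\sum e_iQ_i$. For $i\neq j$, the divisor $\{Q_i=Q_j\}$ is zero in $\mathrm{Pic}(B)\otimes\mathbb{Q}$.
\end{lemma}
Proof: Put $\Delta_{ij}=Q_i^*\OO(Q_j)\in\mathrm{Pic}(B)\otimes\mathbb{Q}$. Then $\Delta_{ij}=\Delta_{ji}$, and $\Delta_{ii}=-\psi_i$, where $\psi_i$ is the cotangent line along $Q_i$. The bundle $\OO(pQ_i-pQ_j)$ is trivial on every fibre, since $pQ_i$ and $pQ_j$ are fibres of a map to $\PP^1$. So it is pulled back from $B$. Comparing its restrictions to $Q_i$ and $Q_j$ gives
\begin{equation}\label{first}
2\Delta_{ij}=-\psi_i-\psi_j .
\end{equation}
Next, $\OO(-\Fix)$ is the pullback of the ideal of the diagonal under $(1,\sigma)$. Its restriction to $\Fix$ is therefore the restriction of the relative cotangent bundle. Thus
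\begin{equation}\label{second}
\psi_j+\sum_ie_i\Delta_{ij}=0 .
\end{equation}
From (\ref{first}) and (\ref{second}) we get $(2-n)\psi_j=\sum_ie_i\psi_i$ for every $j$. Multiplying by $e_j$ and summing gives $(2-2n)\sum_ie_i\psi_i=0$. Since $n>2$, all the $\psi_j$ vanish, and so do all the $\Delta_{ij}$.\hfill\qedsymbol\\

Proof of Proposition \ref{smooth}(ii): We show that $[\overline{S}]=0$ in $A_*(Z^\circ)$ for every small stratum $S$, by induction on the number $s$ of fixed points. Choose $j$ with $e_j>p$. Then $d_j>p$, because $p\nmid d_j$. Let $S'$ be the stratum obtained by lowering $e_j$ by $p$ and adding an unmarked fixed point $Q_0$ of conductor $p$. By Lemma \ref{param}, $\dim S'=\dim S+1$.

Every curve of $S$ is a limit of curves of $S'$ in which $Q_0$ and $Q_j$ come together. This is the deformation of \cite[Section 4.1]{PZ}. Explicitly, put $x_j=0$ and
\[
F=\frac{x^pf(x)}{(x-t)^p}.
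\]
On the generic fibre the pole at $0$ has order $d_j-p$, and the other poles of $f$ keep their orders. At $x=t$ the coefficient of $(x-t)^{1-p}$ is $t^pf'(t)\neq0$, so the conductor there is $p$. The genus is unchanged, and Lemma \ref{good} applies. The points $w_i$ are kept constant.

Choose a normal variety $B$, finite over the closure of $S'$ in $Z^\circ$, which carries the family of curves and sections $Q_0,\dots,Q_s$ as in Lemma \ref{torsion}. The space of curves of $S'$ with numbered fixed points is irreducible by Lemma \ref{param}. So the part of $B$ over $S'$ maps onto it, and the deformations above lift to $B$ after a finite extension. Hence the image of the divisor $E=\{Q_0=Q_j\}$ contains $S$.

A point of $E$ maps either to $S$ or to the closed set of curves with fewer than $s$ fixed points. Pushing forward the relation $[E]=0$ of Lemma \ref{torsion}, we find that a positive multiple of $[\overline{S}]$ is equivalent to a cycle on that closed set. This cycle has dimension less than $n+m-3$. So it is equivalent to a combination of closures of small strata with fewer than $s$ fixed points, and it vanishes by induction.\hfill\qedsymbol

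\subsection{The large strata}

Proof of Proposition \ref{smooth}(iii): Take a curve of the large stratum $S$, and a coordinate in which all the $x_j$ and $w_i$ are finite. Then $f=h(x)/\prod(x-x_j)^{d_j}$, with $\deg h\leq D$ and $h(x_j)\neq0$. Lift $h$, the $x_j$ and the $w_i$ to $W(k)[\zeta]$, obtaining a lift $F$ of $f$. After adding to $F$ a general constant from the maximal ideal, the function $1+\lambda^pF$ has $D$ simple zeros, and poles of orders $d_j$. So $(1+\lambda y)^p=1+\lambda^pF$ is a cover of type $a(d)$. It has $s+D=n$ branch points, and hence genus $g$. By Lemma \ref{good}, $S\subset\widehat{S}$.

It follows that $\widehat{S}$ has pure dimension $n+m-3$. So each component of $\widehat{S}\cap Z^\circ$ is the closure of a large stratum $S'$. It remains to show that $S'=S$ or $S'$ has smaller weight.

Consider a cover of type $a(d)$ with a smooth model whose special fibre lies in $S'$. The fixed divisor of the model is the sum of the $n$ ramification sections. Let $Q$ be a fixed point of the special fibre. Suppose that the sections through $Q$ are those of the poles in a set $J$ and those of $\nu$ zeros. Then the conductor of $Q$ is $e(Q)=|J|+\nu$.

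The generic fibre has a Kummer function $Y$ with $\sigma(Y)=\zeta Y$. It has order $-d_j$ over the $j$-th pole, order $1$ over each zero, and no other zeros or poles. Multiply $Y$ by a constant so that it reduces to a nonzero function $\overline{Y}$ on the special fibre. The order of $\overline{Y}$ at $Q$ is $\nu-\sum_{j\in J}d_j$. But $\zeta$ reduces to $1$, so $\overline{Y}$ is invariant under $\sigma$, and this order is divisible by $p$. Therefore
\begin{equation}\label{congruence}
e(Q)\equiv\sum_{j\in J}e_j\pmod p .
\end{equation}

All conductors of $S$ and of $S'$ lie between $2$ and $p$. By (\ref{congruence}), every $Q$ with $e(Q)\neq p$ receives a pole with $e_j\neq p$. So the first entry of the weight of $S'$ is at most that of $S$. Suppose that they are equal. Then the poles with $e_j\neq p$ specialize bijectively to the points with $e(Q)\neq p$, and by (\ref{congruence}) they keep their conductors. Since the sum of the conductors is $n$ for both strata, $S$ and $S'$ have the same multiset of conductors. Moreover, a marked point can change its conductor only from $p$ to another value. If this happens, the second entry of the weight drops. Otherwise $S'=S$.\hfill\qedsymbol

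\begin{remark}
For $p\geq5$ the passage back to characteristic zero uses (\ref{basechange}), and so gives Theorem \ref{complex} only in cohomology. We do not know whether it holds in the Chow ring over $\mathbb{C}$ for these primes.
\end{remark}

\begin{remark}
The classes $\HH_{a,m}(\alpha)$ are summed over all orderings of the $m$ unramified fibres. We make no claim about the cycles in which these fibres are ordered by the action of $\sigma$, or about cyclic covers of composite degree. Primality enters in section 5.2, where a component of a $\sigma$-curve is either invariant or rational.
\end{remark}

\end{document}
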